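\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\Z{\mathbf Z}\def\T{\mathbf T}\def\R{\mathbf R}
\def\eps{\varepsilon}
\def\cP{\mathcal P}\def\cW{\mathcal W}\def\cG{\mathcal G}\def\cC{\mathcal C}
\newcommand{\stm}[2]{\par\medskip\noindent{\bf #1} {\it #2}\par\medskip}
\newcommand{\hd}[1]{\par\medskip{\bf #1}}

\begin{document}

\title{Flat measures and the spectra of mixing automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The spectral realization problem is solved for a class of unitary operators that includes singular spectra. If the spectral type is flat and dominates an asymptotically doubling measure, then the operator comes from an automorphism of a probability space if and only if it is equivalent to its inverse. There is no other restriction on the multiplicity function, and the automorphism is mixing. In particular, a Riesz product is the spectral type of a mixing automorphism exactly when its coefficients tend to zero, and then it occurs with every even multiplicity function.

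Bibliography: 14 titles.
\end{abstract}

\section{Introduction}

{\bf Realization of spectra.} An automorphism $T$ of a Lebesgue probability space induces a unitary operator on the space $L_2^0$ of functions with zero mean, its \emph{Koopman operator}. The main inverse problem of spectral theory asks which unitary operators $U$ arise in this way. Since $T$ commutes with complex conjugation, $U$ must be unitarily equivalent to $U^{-1}$. In other words, its maximal spectral type is symmetric and its multiplicity function is even. Banach's question on simple Lebesgue spectrum, Rokhlin's on homogeneous spectrum and Kolmogorov's on the group property are all instances of this problem; see \cite{KT}, \cite{KL}, \cite{D}.

\hd{Known constructions.} Singular spectral types are usually computed from a given construction. This is how Riesz products and their generalizations appear for skew products \cite{L} and for rank one. Gaussian and Poisson suspensions contain a chosen operator together with all its symmetric tensor powers. Ryzhikov \cite{R} takes Sidon automorphisms with singular spectrum and Lebesgue tensor square. He obtains mixing suspensions with any multiplicity set of the form $M\cup\{\infty\}$, where the value $\infty$ belongs to the Lebesgue component created by those powers.

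Sometimes the powers cannot be removed. By the Foia\c s--Str\u atil\u a theorem \cite{FS}, an ergodic process with a continuous Kronecker spectral measure is Gaussian. On the positive side, simple Lebesgue spectrum was realized in 2026 by OpenAI \cite{O1}. We know of no earlier theorem that realizes a given continuous singular type with an arbitrary even multiplicity function.

\hd{Flat measures.} Let $\T=\R/\Z$. A finite measure $\sigma$ on $\T$ will be called \emph{flat} if for $\sigma$-almost every $\xi$ and all $a<b$
\begin{equation}\label{flat}
\frac{\sigma([\xi+ar,\xi+br])}{\sigma([\xi-r,\xi+r])}\to\frac{b-a}2,\qquad r\to+0 .
\end{equation}
That is, its tangent measures \cite{P} are multiples of Lebesgue measure. Flatness depends only on the type of $\sigma$.

The uniform version of this property is classical \cite{K}, \cite{GS}. A finite measure $\rho$ is \emph{asymptotically doubling} if it is positive on all arcs and $\rho(I)/\rho(I')\to1$ uniformly over adjacent arcs $I,I'$ of equal length tending to zero. Lebesgue measure is asymptotically doubling, and so are many singular measures.

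\stm{Theorem 1.1.}{Let $U$ be a unitary operator on a separable Hilbert space with maximal spectral type $\sigma$. Suppose that $\sigma$ is flat and that $\rho\ll\sigma$ for some asymptotically doubling measure $\rho$. Then $U$ is equivalent to the Koopman operator of an automorphism of a Lebesgue probability space if and only if $U$ is equivalent to $U^{-1}$. Every such automorphism is mixing.}

Both hypotheses hold if $\sigma$ is equivalent to an asymptotically doubling measure. They also hold if $\sigma$ is the sum of Lebesgue measure and any flat measure.

\hd{Applications.} Every Riesz product with coefficients tending to zero is realized with every even multiplicity function. One may add a Lebesgue component of any prescribed even multiplicity function, and Kolmogorov's group property can be made to hold or to fail (\S5). Simple Lebesgue spectrum is the first special case of the theorem. Our proof does not use \cite{O1}, and it gives no smooth model. In \S6 we show that the limit $1$ in the definition of asymptotic doubling cannot be relaxed to a bound $1+\eps$.

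\hd{Method.} We look for a stationary process with the prescribed covariance whose \emph{linear} span is all of $L_2^0$. It is found by a category argument, in the tradition of Halmos and Rokhlin, among limits of mixtures of torus rotations. A character $k$ of the torus has frequency $k\cdot\alpha$, where $\alpha$ is the random rotation vector. The main step (Lemma 3.1) builds a law of $\alpha$ for which finitely many linearly dependent frequencies have nearly prescribed singular laws simultaneously.

Three devices are borrowed. Placing the frequencies of characters in disjoint parts of the circle is, to our recollection, also a feature of the construction of flat polynomials in \cite{O2}. Lemma 3.2 is a linear forms estimate of the kind used in \cite{GT}. Products of directional derivatives with vanishing projections are familiar from tomography.

\section{Auxiliary statements. Flat measures and Riesz products}

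We write $e(\xi)=\exp(2\pi i\xi)$. The norm of a measure is its total variation, and measures on $\T$ are also regarded as periodic measures on $\R$. For a function $\varphi$ on $\R^m$ put $\varphi_N(x)=N^m\varphi(Nx)$. For a measure $\rho$ on $\T$ put
$$\bar\rho_N(\xi)=N\rho([\xi,\xi+1/N]).$$

\stm{Lemma 2.1.}{Let $\rho$ be asymptotically doubling. The following hold as $N\to\infty$.

{\rm(a)} If $h\in C(\T)$ and $\varphi$ is a piecewise continuous function on $\R$ with exponential decay, then $(h\rho)*\varphi_N=\big(h\int\varphi+o(1)\big)\bar\rho_N$ uniformly on $\T$.

{\rm(b)} For fixed $L$ we have $\bar\rho_{N'}(\xi')/\bar\rho_N(\xi)\to1$ uniformly in $|\xi-\xi'|\le L/N$ and $N/L\le N'\le LN$.

{\rm(c)} If $\varphi$ is piecewise continuous on $\T$ and $N$ is an integer, then $\int_J\varphi(N\xi)\,d\rho=\big(\int\varphi+o(1)\big)\rho(J)$ uniformly over the arcs $J=[j/N,(j+1)/N]$. In particular, $\hat\rho(N)\to0$.}

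Proof. Cutting intervals into equal pieces, we get from the definition
\begin{equation}\label{unif}
\frac{\rho(\xi+J/N)}{\rho(\xi+[0,1]/N)}\to|J|
\end{equation}
uniformly in $\xi$, for each interval $J$ with rational ends. By monotonicity this holds uniformly over all intervals $J$ in a bounded set. Thus $\rho$ has no atoms, and (b), (c) follow, as does (a) for compactly supported $\varphi$.

Adjacent equal arcs have comparable measures at all scales. Hence $\rho([\xi-s/N,\xi+s/N])\le Cs^C\rho([\xi,\xi+1/N])$ for $s,N\ge1$. This controls the tails in (a).

\stm{Lemma 2.2.}{A finite measure $\sigma$ is flat if and only if $\sigma\ll\rho$ for some asymptotically doubling $\rho$. A finite measure which is a countable sum of flat measures is flat.}

Proof. If $\sigma\ll\rho$, flatness follows from (\ref{unif}) and the differentiation theorem for $\rho$.

Next, any sequence $\rho_j$ of asymptotically doubling probability measures is dominated by a single one. Choose $r_j\downarrow0$ so that for $\rho_1,\dots,\rho_j$ the ratios on adjacent equal arcs shorter than $r_j$ are at most $1+1/j$. Put $t_1=1$ and $t_j=2^{-j}\min_{|I|\ge r_j}\rho_1(I)$ for $j\ge2$. If $r_{j+1}\le|I|<r_j$, then $\sum_{i>j}t_i\rho_i(I)\le2^{-j}\rho_1(I)$. So $\sum t_j\rho_j$ is asymptotically doubling.

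Now let $\sigma$ be flat. It has no atoms. By Egorov's theorem it is carried by countably many compact sets $F\subset\operatorname{supp}\sigma$, on each of which (\ref{flat}) is uniform for every $a<b$. It remains to dominate one measure $\sigma|_F$. Uniformity means the following.

\smallskip
$(*)$ For fixed $L$ and $r\to0$, all intervals of length at least $r/L$ in the $Lr$-neighbourhood of a point of $F$ have the same mean $\sigma$-density, up to a factor $1+o(1)$, uniformly in that point.
\smallskip

Put $d(y)=\operatorname{dist}(y,F)$ and
$$\rho=\sigma|_F+w(y)\,dy,\qquad w(y)=\frac{\sigma([y-2d(y),y+2d(y)])}{4d(y)}\quad(y\notin F).$$
The function $w$ is positive and continuous off $F$. Let $I,I'$ be adjacent arcs of length $r\to0$.

Suppose that $\operatorname{dist}(I\cup I',F)>r$. The values of $d$ on $I\cup I'$ differ by a factor at most $3$. So $w$ is constant there up to a factor $1+o(1)$. This follows from $(*)$ when $d$ is small, and from uniform continuity when $d$ is bounded below.

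Suppose that $\operatorname{dist}(I\cup I',F)\le r$. Then $d\le3r$ on $I$, and $\int dy/d(y)\ge1/3$ over each component of $\operatorname{int}I\setminus F$. (The integral is infinite if the component has an end in $F$.) Cut the components into arcs $J$ on which this integral lies in $[1/6,1/3]$. On such an arc $d$ is comparable with $|J|$, so $(*)$ gives $\rho(J)=(1+o(1))\sigma(J)$. Summing, we get $\rho(I)=(1+o(1))\sigma(I)$, and likewise for $I'$. Also $\sigma(I)/\sigma(I')\to1$ by $(*)$.

Thus $\rho$ is finite and asymptotically doubling. The assertion about sums follows from the first two paragraphs.

\hd{Riesz products.} For positive integers $n_j$ with $n_{j+1}\ge3n_j$ and for $a_j\in[-1,1]$, consider the weak limit
\begin{equation}\label{riesz}
\rho=\prod_{j\ge1}(1+a_j\cos2\pi n_j\xi)\,d\xi .
\end{equation}
This symmetric measure is singular if $\sum a_j^2=\infty$ and absolutely continuous otherwise \cite[Ch.~V, \S7]{Z}.

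\stm{Lemma 2.3.}{If $a_j\to0$, then the measure {\rm(\ref{riesz})} is equivalent to an asymptotically doubling measure.}

Proof. We may discard finitely many factors, since they have finitely many zeros. So assume $|a_j|\le1/2$. Fix a large $L$. Given a large $N$, choose $r$ with $n_r\le LN<n_{r+1}$. Write $\rho=P\rho'$, where $P$ is the product of the first $r$ factors.

We have $|P'/P|\le4\pi\sum_{j\le r}|a_j|n_j=o(LN)$. So $P$ is constant up to a factor $1+o(1)$ on arcs of length $2/N$. The probability measure $\rho'$ has $\hat\rho'(q)=0$ for $0<|q|\le n_{r+1}/2$. By the Erd\H os--Tur\'an inequality \cite[Ch.~1]{M}, this gives $|\rho'(I)-|I||\le C/n_{r+1}$ for every arc $I$. Hence $\rho(I)/\rho(I')=1+O(1/L)+o(1)$ for adjacent arcs of length $1/N$, and $L$ is arbitrary.

\section{Measures on a torus with prescribed projections}

Fix a set $K\subset\Z^m$ of $R\ge2$ primitive vectors (the coordinates of each are coprime), no two of them opposite. They are pairwise non-proportional. Let $k_*$ denote the image of a measure under the map $\alpha\mapsto k\cdot\alpha$ from $\T^m$ to $\T$. For a function $H$, the value $k_*H(\xi)$ is the mean of $H$ over the fibre $\{k\cdot\alpha=\xi\}$. For smooth $H$,
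\begin{equation}\label{der}
k_*(\partial_vH)=(k\cdot v)(k_*H)',\qquad v\in\R^m .
\end{equation}
In particular, $|\nabla f|\le\Lambda f$ implies $|(k_*f)'|\le\Lambda\,k_*f$.

Let $\Gamma$ be the probability density on $\R^m$ proportional to $\exp(-\sqrt{1+|x|^2})$. It satisfies $|\nabla\Gamma|\le\Gamma$ and $|\partial^\beta\Gamma|\le C_\beta\Gamma$.

The first lemma replaces a smooth density by a nearby measure whose projections have a prescribed fine structure.

\stm{Lemma 3.1.}{Let $\rho^k$, $k\in K$, be asymptotically doubling measures and let $0<\eps<1$. There is $L$ such that the following holds for all large $N$. For every smooth probability density $f>0$ on $\T^m$ with $|\nabla f|\le(N/L)f$, there is a probability measure $\nu$ with
$$\Big\|k_*\nu-\frac{k_*f}{\bar\rho^k_N}\,\rho^k\Big\|<\eps\quad(k\in K),\qquad
\Big|\int\varphi\,d\nu-\int\varphi f\Big|\le\frac{C_\varphi}N\quad(\varphi\in C^\infty).$$
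The constant $C_\varphi$ depends only on $\varphi$ and $K$.}

Proof. \emph{The targets.} Choose a smooth real function $\psi$ supported in $[-1,1]$, with integral $1$ and with vanishing moments of orders $1,\dots,R-1$. The moments of $\psi_2-\psi$ of orders $0,\dots,R-1$ vanish. Therefore
$$\psi_2-\psi=\Psi^{(R-1)},\qquad\operatorname{supp}\Psi\subset[-1,1],\qquad\int\Psi=0 .$$
Put $N_j=2^jN$ and
$$\tau_k=g_k\rho^k,\qquad g_k=(1-\eps/4)\,k_*f/\bar\rho^k_N .$$
By Lemma 2.1(b), $g_k$ is constant up to a factor $1+O(1/L)+o(1)$ on arcs of length $2/N$. By Lemma 2.1(a), for each $\varphi$ among $\psi,\Psi,\Psi',\dots,\Psi^{(R)}$,
$$\tau_k*\varphi_{N_j}=g_k\,\bar\rho^k_{N_j}\Big(\int\varphi+O(1/L)+o(1)\Big)$$
as $N\to\infty$, uniformly in $j\ge0$ and in $f$. Let $\eta>0$ be a small number depending only on $K$, to be fixed below. For large $L\ge2$ and large $N$ we obtain
\begin{equation}\label{small}
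\big|\tau_k*(\Psi^{(s)})_{N_j}\big|\le\eta\;\tau_k*\psi_{N_j}\qquad(0\le s\le R,\ j\ge0),
\end{equation}
\begin{equation}\label{start}
(1-\eps/2)\,k_*f\le\tau_k*\psi_N\le k_*f .
\end{equation}

\emph{The induction.} Starting from $f_0=f$, we construct smooth probability densities $f_j>0$ such that
\begin{equation}\label{ind}
|\nabla f_j|\le\tfrac12N_jf_j,\qquad k_*f_j=k_*f+\tau_k*(\psi_{N_j}-\psi_N)\quad(k\in K).
\end{equation}
For $k'\in K\setminus\{k\}$ choose $v_{kk'}\in\R^m$ with $k\cdot v_{kk'}=1$ and $k'\cdot v_{kk'}=0$. Put $D_k=\prod_{k'\ne k}\partial_{v_{kk'}}$. By (\ref{der}),
\begin{equation}\label{ghost}
k_*(D_kH)=(k_*H)^{(R-1)},\qquad k'_*(D_kH)=0\quad(k'\ne k).
\end{equation}

Suppose that $f_j$ has been constructed. Put $F_k=N_j^{1-R}\,\tau_k*\Psi_{N_j}$, so that
$$F_k^{(R-1)}=\tau_k*(\psi_{N_{j+1}}-\psi_{N_j}).$$
From (\ref{start}) and (\ref{ind}) we have $k_*f_j\ge\tau_k*\psi_{N_j}$. Hence (\ref{small}) gives
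$$|F_k^{(s)}|\le\eta N_j^{s+1-R}\,k_*f_j,\qquad0\le s\le R .$$

Let $\tilde f=f_j*\Gamma_{N_j}$. Below, $C$ depends only on $K$. Since $|\log f_j(\alpha+y)-\log f_j(\alpha)|\le N_j|y|/2$, we have
$$\tilde f\ge f_j/C,\qquad|\partial^\beta\tilde f|\le CN_j^{|\beta|}f_j\quad(|\beta|\le R).$$
By (\ref{der}), the same estimates hold for $k_*\tilde f$ in terms of $k_*f_j$. Define
$$H_k(\alpha)=\tilde f(\alpha)\,\frac{F_k(k\cdot\alpha)}{k_*\tilde f(k\cdot\alpha)},\qquad f_{j+1}=f_j+\sum_{k\in K}D_kH_k .$$
Then $k_*H_k=F_k$, and (\ref{ghost}) gives the second relation in (\ref{ind}) for $j+1$. The total mass is unchanged. By the Leibniz rule,
$$|\partial^\beta H_k|\le C\eta N_j^{|\beta|+1-R}f_j\qquad(|\beta|\le R).$$
We fix $\eta$ so small that this implies
$$|f_{j+1}-f_j|\le\tfrac14f_j,\qquad|\nabla(f_{j+1}-f_j)|\le\tfrac14N_jf_j .$$
Then $f_{j+1}>0$ and $|\nabla f_{j+1}|\le\frac34N_jf_j\le\frac12N_{j+1}f_{j+1}$. The induction is complete.

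\emph{The limit.} Integration by parts gives $|\int\varphi\,(f_{j+1}-f_j)|\le C_\varphi N_j^{1-R}$ for smooth $\varphi$. So $f_j\,d\alpha$ converges weakly to a probability measure $\nu$, which satisfies the second assertion. By (\ref{ind}),
$$k_*\nu=\tau_k+(k_*f-\tau_k*\psi_N)\,d\xi .$$
The last term has norm at most $\eps/2$ by (\ref{start}). Also $\|\tau_k\|\le1$, so dividing $\tau_k$ by $1-\eps/4$ changes it by at most $\eps/3$. The lemma is proved.

\hd{Colourings of the circle.} Fix $n\ge1$ and the set of colours $\cC=\{\pm1,\dots,\pm n\}$. A \emph{colouring} is a partition of $\T$, up to finitely many points, into finite unions of arcs $E_c$, $c\in\cC$, with $E_{-c}=-E_c$. Put $\chi_c=2n\mathbf 1_{E_c}$.

\stm{Lemma 3.2.}{For every $\eps>0$ there is a colouring with the following property. For each map $c:K\to\cC$ there is a smooth probability density $B>0$ on $\T^m$ such that $\|k_*B-\chi_{c(k)}\|_{L_1}<\eps$ for all $k\in K$.}

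Proof. Cut $(0,1/2)$ into $q$ equal arcs and colour them independently and uniformly. Give the reflected arcs the opposite colours. Put $B_0(u)=\prod_{k\in K}\chi_{c(k)}(k\cdot u)$. Then $k_*B_0=\chi_{c(k)}V$, where $V$ is the projection under $k$ of the product of the remaining factors.

Let $(u,u')$ have Haar distribution on the connected group $\{k\cdot u=k\cdot u'\}$. The $2(R-1)$ points $k'\cdot u$, $k'\cdot u'$, where $k'\ne k$, are almost surely distinct up to sign. Indeed, by non-proportionality, the sum and the difference of any two of them are non-trivial characters of this group. So with probability tending to $1$ as $q\to\infty$, these points lie in independently coloured arcs.

Each $\chi_c(\xi)$ has expectation $1$ and is at most $2n$. Hence the expectations of $\int V$ and $\int V^2$ tend to $1$, and $\|V-1\|_{L_2}\to0$ in probability. Also $\int\chi_c\to1$ in probability. There are finitely many pairs $(c(\cdot),k)$, so one colouring makes all these errors small. It remains to approximate $B_0$ in $L_1$ by a smooth positive density.

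\stm{Theorem 3.3.}{For every $\eps>0$ there is a colouring with the following property. Let $\nu$ be a probability measure on $\T^m$, let $c:K\to\cC$, and let $\rho^k$, $k\in K$, be asymptotically doubling. Then for all large integers $Q$ there are probability measures $\nu_Q$ such that:

{\rm(i)} $\limsup_Q|\int\varphi\,d\nu_Q-\int\varphi\,d\nu|\le\eps\max|\varphi|$ for every continuous $\varphi$;

{\rm(ii)} $\|k_*\nu_Q-\chi_{c(k)}(Q\xi)\,h_{k,Q}\,\rho^k\|<\eps$ for all $k\in K$, with some functions $h_{k,Q}\ge0$. If $k_*\nu=h\rho^k$, one can take $h_{k,Q}=h$.}

Proof. Take the colouring and the density $B$ from Lemma 3.2 with accuracy $\eps/10$. Fix a large $L_1$ and put
$$b=\nu*\Gamma_{Q/L_1},\qquad f_*(\alpha)=b(\alpha)B(Q\alpha).$$
Then $|\nabla b|\le(Q/L_1)b$. So translation by a vector of length $O(1/Q)$ changes $b$ by a factor $1+O(1/L_1)$. Here and below the constants in $O(1/L_1)$ depend only on $K$.

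Averaging over translations by $[0,1/Q]^m$, we get for continuous $\varphi$
\begin{equation}\label{weak}
\int\varphi f_*=\int\varphi\,d\nu+O(1/L_1)\max|\varphi|+o(1).
\end{equation}
Now average over translations by $\Delta/Q$, where $\Delta$ is a fundamental domain of the lattice $\Z^m\cap k^\perp$ in $k^\perp$. These translations do not change projections under $k$. We get
\begin{equation}\label{proj}
k_*f_*(\xi)=(1+O(1/L_1))\,k_*b(\xi)\,k_*B(Q\xi).
\end{equation}

The density $f=f_*/\int f_*$ satisfies $|\nabla f|\le\Lambda Qf$, with $\Lambda$ independent of $Q$. Let $\nu_Q$ be given by Lemma 3.1 with accuracy $\eps/10$ and $N=L\Lambda Q$. For large $L_1$, property (i) follows from (\ref{weak}).

Put $h_{k,Q}=k_*b/\bar\rho^k_N$. On each arc $[j/Q,(j+1)/Q]$ the function $k_*b$ is constant up to a factor $1+O(1/L_1)$. So Lemma 2.1(b),(c) gives, for piecewise continuous $\varphi\ge0$ and uniformly in $\nu$,
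\begin{equation}\label{equi}
\int\varphi(Q\xi)\,h_{k,Q}\,d\rho^k=(1+O(1/L_1))\Big(\int\varphi+o(1)\Big).
\end{equation}
Apply this to $\varphi=k_*B$ and to $\varphi=|k_*B-\chi_{c(k)}|$. Together with (\ref{proj}) and Lemma 3.1, it gives (ii) with $\eps/2$ in place of $\eps$, for large $L_1$ and $Q$.

Finally, let $k_*\nu=h\rho^k$. Then $h_{k,Q}=\big((h\rho^k)*\kappa_{Q/L_1}\big)/\bar\rho^k_N$, where $\kappa$ is the image of $\Gamma$ under $x\mapsto k\cdot x$. This formula defines positive operators on $L_1(\rho^k)$. Their norms are bounded, by (\ref{equi}) with $\varphi=1$. They converge to the identity on continuous functions, by Lemma 2.1(a),(b). Hence $h_{k,Q}\to h$ in $L_1(\rho^k)$. Since $\chi_c\le2n$, we may replace $h_{k,Q}$ by $h$. The theorem is proved.

\section{Wave processes and the realization of flat spectra}

We now prove Theorem 1.1. Necessity was noted in \S1. By the hypothesis and Lemma 2.2, there are asymptotically doubling measures with
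$$\rho_-\ll\sigma\ll\rho_+ .$$
By Lemma 2.1(c), the Fourier coefficients of $\rho_+$ tend to zero. The same is then true for every measure absolutely continuous with respect to $\rho_+$. So any realization of $U$ is mixing.

Let $U$ be equivalent to $U^{-1}$. We may take $\sigma$ to be a symmetric probability measure, and the multiplicity function $M\ge1$ to be even and Borel. Put $\sigma_i=\sigma|_{\{M\ge i\}}$ for $i\ge1$. Then $U$ is the operator of multiplication by $e(\xi)$ on $\bigoplus_iL_2(\sigma_i)$.

\hd{The space of processes.} Let $\cP$ be the set of laws of real stationary processes $x=(x_i(n))_{i\ge1,\,n\in\Z}$ with zero mean and with
$$\mathbf E\,x_i(n)x_{i'}(0)=\delta_{ii'}\int e(n\xi)\,d\sigma_i .$$
In the weak topology $\cP$ is a Polish space. Indeed, the stationary laws with $\mathbf E\,x_i(0)^2\le\|\sigma_i\|$ for all $i$ form a compact metrizable set. Those with equality form a $G_\delta$ subset, by lower semicontinuity. On this subset weak convergence implies convergence of first and second moments, so $\cP$ is closed in it.

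For $\mu\in\cP$, let $H_\mu\subset L_2^0(\mu)$ be the closed linear span of the coordinates. The shift acts on $H_\mu$ as $U$. We must find $\mu$ with $H_\mu=L_2^0(\mu)$.

Let $\cG$ be the countable family of sines and cosines of finite rational linear combinations of the coordinates. It spans a dense subspace of every $L_2(\mu)$, and its integrals determine the topology of $\cP$. For $g\in\cG$ put
$$d_g(\mu)=\operatorname{dist}_{L_2(\mu)}(g,\mathbf C\oplus H_\mu).$$
This is an infimum of continuous functions of $\mu$, so the sets $\{d_g<\delta\}$ are open.

\hd{Wave processes.} A \emph{wave system} consists of a probability space $(\Omega,P)$, a measurable map $\alpha:\Omega\to\T^\infty$, and the automorphism
$$S(\omega,\theta)=(\omega,\theta+\alpha(\omega))$$
of $\Omega\times\T^\infty$ with the measure $P\times\mathrm{Haar}$. A square integrable function has an expansion $F=\sum_ka_k(\omega)e(k\cdot\theta)$ over finitely supported integer vectors $k$. Its spectral measure is $\sum_k(k\cdot\alpha)_*(|a_k|^2P)$. The operator $\varphi(S)$, for a Borel function $\varphi$ on $\T$, multiplies $a_k$ by $\varphi(k\cdot\alpha)$.

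A \emph{wave process} is a family $x_i(n)=x_i\circ S^n$, where the functions
$$x_i=\sum_{k\ne0}a_{i,k}(\omega)e(k\cdot\theta)$$
are real and $a_{i,k}a_{i',k}=0$ for $i\ne i'$. Its components are uncorrelated at all lags. Let $\cW$ be the set of laws in $\cP$ that come from wave processes.

A symmetric measure $\lambda\ne0$ is the spectral measure of the \emph{random cosine} $\sqrt{2\|\lambda\|}\cos2\pi\theta_j$, where $\alpha_j$ has law $\lambda/\|\lambda\|$. Taking independent random cosines, we see that $\cW$ is not empty.

\stm{Lemma 4.1.}{For every $\eps>0$, a wave system is a factor of another wave system, with the following properties. Wave processes lift to wave processes. In the lift of any $F$ with zero mean, the terms with non-primitive $k$, including $k=0$, have total norm at most $\eps\|F\|$.}

Proof. Let $J$ be a prime. Take $J$ independent copies $(\omega_j,\theta_j)$, $j\in\Z/J\Z$, of the system. Add a variable $t\in\T^r$ with zero frequency, and put $s(t)=\sum_{i\le r}\lfloor Jt_i\rfloor\bmod J$. The factor map is $(\omega_{s(t)},\theta_{s(t)})$. The lift of $F$ is
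$$\sum_j\mathbf 1_{\{s=j\}}(t)\,F(\omega_j,\theta_j),$$
and this formula shows that wave processes lift to wave processes.

Let $\Pi$ be the projection in $L_2(\T^r)$ onto the non-primitive characters, including the trivial one. A character whose $t$-part is primitive is itself primitive. The functions $F(\omega_j,\theta_j)$ are orthogonal. So the squared norm in question is at most
$$\|F\|^2\sum_j\|\Pi\mathbf 1_{\{s=j\}}\|^2=\frac{\|F\|^2}J\sum_{b=0}^{J-1}\|\Pi\,e(bs/J)\|^2 .$$
Let $b\ne0$. The function $e(b\lfloor Jt_1\rfloor/J)$ has non-zero Fourier coefficients at the coprime integers $b$ and $b-J$. As $r\to\infty$, almost all the Fourier mass of $e(bs/J)$ lies on vectors that have both these integers among their coordinates. So $\|\Pi e(bs/J)\|\to0$. Choose $J>2/\eps^2$ and then $r$ large.

\stm{Theorem 4.2.}{For every $g\in\cG$ and $\delta>0$, the set $\cW\cap\{d_g<\delta\}$ is dense in $\cW$.}

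Proof. Fix $\mu\in\cW$ and a neighbourhood of $\mu$ defined by the integrals of $g_1,\dots,g_p\in\cG$. Let these functions and $g$ depend only on $x_i(n)$ with $i,|n|\le d$. For a tuple $F=(F_1,\dots,F_d)$ write $g[F]=g((F_i\circ S^n))$. Then $\|g[F]-g[F']\|\le C\max_i\|F_i-F_i'\|$, and likewise for the $g_j$. From now on $C$ depends only on $d,g,g_1,\dots,g_p$. Fix a small $\eps>0$.

\hd{Step 1. Finitely many waves.} By Lemma 4.1 we can represent $\mu$ by a wave process $x$ so that the following holds. There are a set $K\subset\Z^m$ as in \S3 and a finite partition of $\Omega$ into sets $A$ of positive measure. They define the \emph{waves}
$$u_w=\mathbf 1_A(\omega)\,e(k\cdot\theta),\qquad w=(A,k),\quad k\in K\cup(-K).$$
There are real functions $X_1,\dots,X_d,G$, each a linear combination of waves, with
\begin{equation}\label{first}
\|x_i-X_i\|<\eps,\qquad\|g[x]-\gamma-G\|<\eps,\qquad\gamma=\int g\,d\mu .
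\end{equation}
We can also arrange that $u_w$ occurs in $X_i$ only if $a_{i,k}\ne0$ on $A$.

So $X_i=\sum_{w\in W_i}a_wu_w$, with constants $a_w\ne0$ and disjoint sets $W_i$. Call the remaining waves \emph{idle}, and write $-w=(A,-k)$. Let $\nu_A$ be the image of $P|_A$ under $(\alpha_1,\dots,\alpha_m)$. The wave $u_w$ has spectral measure $\nu_w=k_*\nu_A$, and $X_i$ has spectral measure $\tau_i=\sum_{w\in W_i}|a_w|^2\nu_w$. We have
\begin{equation}\label{tau}
\nu_w\ll\sigma_i\quad(w\in W_i),\qquad\|\tau_i-\sigma_i\|\le C\eps .
\end{equation}

\hd{Step 2. Distribution of colours.} Choose $n$ so that $2n\eps$ exceeds the number of waves. Give each idle wave its own colour $c_w$, with $c_{-w}=-c_w$, and put $C_w(\xi)=\{c_w\}$ for all $\xi$.

For $w\in W_i$ let $p_w$ be the density of $|a_w|^2\nu_w$ with respect to $\tau_i$. Choose versions with $\sum_{w\in W_i}p_w\le1$ and $p_{-w}(-\xi)=p_w(\xi)$. For $\xi\in(0,1/2)$ choose, in a Borel way, sets $C_w(\xi)\subset\cC$ with
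$$|C_w(\xi)|=\lfloor2n(1-\eps)p_w(\xi)\rfloor+1 .$$
We require that they avoid the idle colours and are disjoint for different $w$ in the same $W_i$. There are enough colours by the choice of $n$. Put $C_{-w}(-\xi)=-C_w(\xi)$. The points $0$ and $1/2$ are $\sigma$-null and can be ignored.

\hd{Step 3. New frequencies.} Let $\eps'>0$ be small in terms of everything chosen so far. Take the colouring from Theorem 3.3 with accuracy $\eps'$.

For each $A$, given $\alpha$, choose the colours $c(k)\in C_{(A,k)}(k\cdot\alpha)$, $k\in K$, uniformly and independently. This splits $\nu_A$ into finitely many measures $\nu_{A,c}$, indexed by the maps $c:K\to\cC$. Apply Theorem 3.3 to each non-zero $\nu_{A,c}$, after normalization, with one large $Q$ for all of them. Take $\rho^k=\rho_-$ if $(A,k)$ is idle, and $\rho^k=\rho_+$ otherwise. In the second case $k_*\nu_{A,c}\ll\rho_+$ by (\ref{tau}).

Restore the masses and sum over $c$. This gives measures $\nu_A'$ with $\|\nu'_A\|=P(A)$. They define a new wave system $S'$, in which the parameter is a pair $(A,\alpha)$ with $\alpha\in\T^m$ distributed according to $\nu_A'$. The functions $u_w,X_i,G$ are defined on it by the same formulas.

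The quantities $\int g_j[X]$ and $\|g[X]-\gamma-G\|^2$ have the form $\sum_A\int\Phi_A\,d\nu_A$, with continuous functions $\Phi_A$ fixed in Step 1. So (\ref{first}) and Theorem 3.3(i) give, in the new system,
\begin{equation}\label{local}
\Big|\int g_j[X]-\int g_j\,d\mu\Big|\le C\eps,\qquad\|g[X]-\gamma-G\|\le C\eps .
\end{equation}

Put
$$F_w=\{\xi:\ Q\xi\in E_c\ \text{for some }c\in C_w(\xi)\},$$
so that $F_{-w}=-F_w$. By Theorem 3.3(ii), and by reflection for $k\in-K$, the new spectral measure $\nu_w'$ of $u_w$ is within $\eps'P(A)$ of a measure $\nu_w^*$ carried by $F_w$. For idle $w$ we have $\nu_w^*\ll\sigma$. For $w\in W_i$,
$$\nu_w^*=\frac{2n}{|C_w|}\,\mathbf 1_{F_w}\nu_w\ll\sigma_i,\qquad|a_w|^2\nu_w^*\le\frac{\mathbf 1_{F_w}\tau_i}{1-\eps}.$$
The sets $F_w$, $w\in W_i$, are disjoint. Hence the new spectral measure of $X_i$ is within $\eps'\|X_i\|^2$ of a measure bounded by $\tau_i/(1-\eps)$. Its total mass is still $\|\tau_i\|$. It is therefore within $C\eps$ of $\tau_i$, and so within $C\eps$ of $\sigma_i$.

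\hd{Step 4. Exact covariance.} Add the idle waves to $W_1$, giving them a coefficient $a_w=t>0$ that is as small as we please. For each $i$ the sets $F_w$, $w\in W_i$, remain disjoint.

Let $\mathcal N$ be a symmetric $\sigma$-null set containing $0$ and $1/2$ and carrying the $\sigma$-singular parts of all the $\nu_w'$. For $w\in W_i$ put
$$F_w'=(F_w\cap\{M\ge i\})\setminus\mathcal N,\qquad u_w'=\mathbf 1_{F_w'}(S')u_w,$$
and let $X_i'=\sum_{w\in W_i}a_wu_w'$. Since $\nu_w^*$ is carried by $F_w'$, we have $\|u_w-u_w'\|^2\le\eps'$. Thus, for small $\eps'$ and $t$:

\smallskip
(a) $X_i'$ is real, and $\|X_i'-X_i\|<\eps$;

(b) the spectral measure of $X_i'$ is $q_i\sigma_i$ with $q_i$ even, and $\|q_i\sigma_i-\sigma_i\|\le C\eps$;

(c) $G$ is within $\eps$ of the span of the functions $u_w'$.
\smallskip

\noindent Moreover, $\mathbf 1_{F_w'}(S')X_i'=a_wu_w'$ for $w\in W_i$. So each $u_w'$ lies in the cyclic space of the corresponding $X_i'$.

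For $i>d$ put $X_i'=0$ and $q_i=0$. Let $z_i$ be a random cosine with spectral measure $\sigma_i|_{\{q_i=0\}}$, or zero if this measure vanishes. We place it on the unused coordinate $\theta_{m+i}$, with an independent frequency. Define
$$x_i'=\big(q_i^{-1/2}\mathbf 1_{\{q_i>0\}}\big)(S')X_i'+z_i .$$
This is a wave process, and $x_i'$ has spectral measure exactly $\sigma_i$. So its law $\mu'$ belongs to $\cW$. For $i\le d$,
$$\|x_i'-X_i'\|^2=\int(1-\sqrt{q_i})^2\,d\sigma_i\le\|q_i\sigma_i-\sigma_i\|\le C\eps .$$
Also $X_i'=\sqrt{q_i}(S')x_i'$. Therefore all the $u_w'$ lie in the closed span of the process $x'$.

Combining this with (a), (c) and (\ref{local}), we obtain
$$\Big|\int g_j\,d\mu'-\int g_j\,d\mu\Big|\le C\sqrt\eps,\qquad d_g(\mu')\le C\sqrt\eps .$$
Since $\eps$ is arbitrary, the theorem is proved.

\hd{End of the proof of Theorem 1.1.} The closure of $\cW$ in $\cP$ is a non-empty Polish space. By Theorem 4.2, the sets $\{d_g<1/j\}$, $g\in\cG$, $j\ge1$, are open and dense in it. By Baire's theorem there is $\mu\in\cP$ with $d_g(\mu)=0$ for all $g\in\cG$. Then $L_2^0(\mu)=H_\mu$, and the Koopman operator of the shift is equivalent to $U$.

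\section{Riesz products, spectral multiplicities, the group property}

\stm{Theorem 5.1.}{For a Riesz product $\rho$ of the form {\rm(\ref{riesz})} the following are equivalent:

{\rm(i)} $a_j\to0$;

{\rm(ii)} $\rho$ is the maximal spectral type of a mixing automorphism;

{\rm(iii)} for every even Borel function $M:\T\to\{1,2,\dots,\infty\}$ there is a mixing automorphism with maximal spectral type $\rho$ and multiplicity function $M$.}

Proof. Lemma 2.3 and Theorem 1.1 show that (i) implies (iii). Clearly (iii) implies (ii). Finally, (ii) implies (i), because $\hat\rho(n_j)=a_j/2$.

\medskip
In the mixing suspensions of \cite{R} the singular part comes with a Lebesgue component of infinite multiplicity. For flat spectra the two parts can be prescribed independently.

\stm{Corollary 5.2.}{Let $\rho$ be a singular symmetric flat measure. Let $M$ and $M'$ be even Borel functions with values in $\{0,1,\dots,\infty\}$. Suppose that either $M'\ge1$ everywhere, or $\rho$ is asymptotically doubling and $M\ge1$ everywhere. Then some mixing automorphism has singular part of multiplicity $M$ over $\rho$ and absolutely continuous part of multiplicity $M'$.}

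Indeed, the spectral type is flat by Lemma 2.2, and it dominates Lebesgue measure or $\rho$. In particular, every non-empty subset of $\{1,2,\dots,\infty\}$ is a multiplicity set over a single fixed singular measure.

\stm{Corollary 5.3.}{For every even Borel function $M\ge1$ there are two mixing automorphisms with singular spectral types $\sigma,\sigma'$ and multiplicity function $M$, such that $\sigma*\sigma$ is absolutely continuous and $\sigma'*\sigma'\ll\sigma'$.}

Proof. The convolution power $\rho^{*p}$ of (\ref{riesz}) is the Riesz product with coefficients $2(a_j/2)^p$. For $\sigma$ take $\rho$ with $a_j=j^{-1/2}$. For $\sigma'$ take $\sum_{p\ge1}2^{-p}\rho^{*p}$ with $a_j=1/\log(j+2)$. All its terms are singular, and Lemmas 2.2 and 2.3 allow us to apply Theorem 1.1.

\section{Remarks on the limits of realization}

Some Riesz products are not spectral types even when mixing is not required.

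\stm{Proposition 6.1.}{Let $0\le a_j\le1/2$. The measure $\rho=\prod_j(1-a_j\cos2\pi4^j\xi)\,d\xi$ is the maximal spectral type of a Koopman operator if and only if $a_j\to0$.}

Proof. Sufficiency is contained in Theorem 5.1. Suppose that $a_j\to a>0$ along a subsequence. For fixed $q$ and large $j$ we have $\hat\rho(4^j+q)=-(a_j/2)\hat\rho(q)$. If an automorphism $T$ of $(X,\mu)$ has spectral type $\rho$, then along this subsequence $T^{4^j}\to-(a/2)I$ weakly on $L_2^0$. Hence
$$\mu(A\cap T^{4^j}A)\to\mu(A)^2-\frac a2\,\mu(A)(1-\mu(A)).$$
The limit is negative when $\mu(A)>0$ is small. Such sets exist, since $L_2^0$ is infinite-dimensional. This is a contradiction.

\hd{Sharpness of asymptotic doubling.} Take $a_j=a$ constant and small in Proposition 6.1. The proof of Lemma 2.3 with $L=a^{-1/2}$ gives $\rho(I)/\rho(I')\le1+C\sqrt a$ for all short adjacent arcs of equal length. So for every $\eps>0$ there is a symmetric measure with these ratios at most $1+\eps$ that is not the spectral type of any Koopman operator.

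\hd{What remains open.} Flat measures have dimension one, so Theorem 1.1 says nothing about thinner spectra and does not solve the realization problem in general. The measure $\rho_-$ was used only to accommodate the idle waves. \emph{Can the condition $\rho_-\ll\sigma$ be replaced by the condition that the flat measure $\sigma$ has full support?}

\noindent Keywords: spectral realization, singular spectrum, spectral multiplicity, Riesz products, asymptotically doubling measures, mixing.

\end{document}
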